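\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\lead}[1]{\medskip\noindent{\bf #1}}

\title{Truthful-in-Expectation Auctions with Feasible Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Truthfulness in expectation is the weakest of the standard prior-free notions of incentive compatibility. For combinatorial auctions with XOS bidders, the known communication lower bounds that separate mechanisms from algorithms do not apply to it. The first part of this paper shows that it has a cost nevertheless. For every $\delta>0$, a truthful-in-expectation mechanism for two XOS bidders that guarantees a $1/2+\delta$ fraction of the optimal welfare needs communication exponential in the number of items. The constant is tight: a coin flip achieves $1/2$, while non-truthful protocols achieve $3/4$. The bound makes no assumption on the payments. It holds even for nearly additive valuations, where a one-round protocol is almost optimal.

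The second part gives a truthful-in-expectation mechanism that uses polynomial communication and obtains a $1/k$ fraction of the optimal welfare from up to $k(k+1)/2$ XOS bidders, whatever the number of items. Hence $1/2$ is the exact optimal ratio for both two and three bidders, and a ratio of order $1/\sqrt n$ is achievable for $n$ bidders.
\end{abstract}

\section{Introduction}

In a combinatorial auction, $m$ items are divided among $n$ bidders. Each bidder privately knows a value for every bundle of items, and the designer wants an allocation of high total value, or \emph{welfare}. Two obstacles stand in the way. The valuations are too long to be communicated in full, and the bidders may lie about them.

Either obstacle can be handled on its own. The VCG mechanism (Vickrey, 1961; Clarke, 1971; Groves, 1973) is truthful and optimal, but it needs exponential communication (Nisan \& Segal, 2006). If incentives are ignored, polynomial communication gives constant-factor approximations for broad classes of valuations. For XOS valuations, which are the maxima of additive functions, the achievable ratio is $1-(1-1/n)^n$ (Dobzinski \& Schapira, 2006; Feige, 2009).

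Nisan and Ronen (2007) showed that these two solutions do not combine in the obvious way. An approximation algorithm equipped with VCG payments is truthful essentially only when it optimizes exactly over its own range. They left open whether other techniques could do better, and they listed randomized allocation algorithms among the cases not covered by their theorems.

This paper studies the question for mechanisms that are \emph{truthful in expectation}, meaning that no lie raises a bidder's expected utility. The class contains all deterministic truthful mechanisms and all distributions over them, which are called \emph{universally truthful}. It also contains the mechanisms built on linear programming (Lavi \& Swamy, 2011). For unrestricted valuations, it matches the best algorithms up to a constant factor.

\subsection{Lotteries Do Not Remove the Cost of Truthfulness}

With two bidders, giving all the items to a random bidder is truthful and yields half of the optimal welfare. Our main result is that no feasible mechanism does better.

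\lead{Theorem:} For every $\delta>0$, any truthful-in-expectation mechanism that gives a $(1/2+\delta)$-approximation for two or more XOS bidders needs $2^{\Omega(m)}$ bits of communication.

\medskip
Algorithms achieve $3/4$ for two bidders and more than $1-1/e$ for any number of bidders, so the theorem separates mechanisms from algorithms for every $n\ge2$. The hard valuations are within a $\delta$ fraction of additive ones. For exactly additive valuations, separate second-price auctions are truthful and optimal. An arbitrarily small perturbation of this domain thus takes the best feasible mechanism from the optimum down to a coin flip.

The closest earlier result is that of Assadi, Khandeparkar, Saxena, and Weinberg (2020). They proved a bound of $3/4-1/240$ for two XOS bidders. It applies to deterministic mechanisms, and to universally truthful ones that attain the ratio with probability noticeably above $1/2$. Ron, Thomas, Weinberg, and Zhang (2024) separated deterministic mechanisms from algorithms for three bidders who are each subadditive or single-minded. Both works rest on the taxation complexity method of Dobzinski (2016), and Dobzinski showed that this method fails for truthfulness in expectation. Other communication lower bounds concern narrower classes, such as VCG-based mechanisms (Qiu \& Weinberg, 2024) and protocols with dominant strategies (Qiu, 2026). Truthful-in-expectation mechanisms are known to be weak when they are limited to value queries or to polynomial time (Dughmi \& Vondr\'ak, 2011; Dobzinski \& Vondr\'ak, 2012), but those results leave demand queries and general protocols untouched.

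Our proof does not characterize mechanisms and does not count menus. We give one bidder, Bob, a slight preference that truthfulness forces the mechanism to honor. As a result, whenever the mechanism keeps Alice's favorite items away from Bob, it must hand him a small secret set that is very sensitive to her report. Alice could profit from this sensitivity if she happened to guess one of exponentially many secrets. To remain truthful, the mechanism would have to detect the lucky guess, and that is a set disjointness problem.

Several ingredients are borrowed. The incentive inequality that we use is weak monotonicity (Bikhchandani et al., 2006). Reducing from disjointness through exponentially long lists of bundles is standard (Nisan \& Segal, 2006; Dobzinski, Nisan, \& Schapira, 2010). The idea that a feasible mechanism cannot offer a bidder a bargain that is hard to find is due to Dobzinski (2011), and Dughmi and Vondr\'ak (2011) extended it to lotteries.

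\subsection{The Group Lottery Mechanism}

The two-bidder bound might suggest that the trivial ratio $1/n$ is optimal whenever $n$ is fixed and $m$ is large. The second part of the paper shows that this is false.

\lead{Theorem:} For $n\le k(k+1)/2$ XOS bidders, there is a truthful-in-expectation $1/k$-approximation with polynomial communication.

\medskip
For three bidders this gives $1/2$, which matches the lower bound. In general the ratio is at least $1/\lceil\sqrt{2n}\,\rceil$.

Earlier guarantees are stated in terms of the number of items. Dobzinski, Fu, and Kleinberg (2010) gave a truthful-in-expectation mechanism that loses a factor $O(\log m/\log\log m)$. A long line of universally truthful mechanisms has reached a loss of $O(\log\log m)$ (Rubinstein \& Singla, 2026). We know of no earlier guarantee better than $1/n$ that is independent of $m$. Our mechanism uses the fractional VCG mechanism of Lavi and Swamy (2011). It also uses an observation from the work of Kesselheim, Radke, T\"onnis, and V\"ocking (2013) on secretary problems: a random participant in an optimal solution is unlikely to hold any particular item. Reiffenh\"auser (2019) similarly applies VCG to the remaining items in online matching.

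We do not decide whether a constant ratio is achievable for all $n$ at once.

\section{Preliminaries}

This section defines the model and collects the tools that we need.

\subsection{Combinatorial Auctions}

\begin{definition}{\bf (combinatorial auction)}
There are $n$ bidders and a set $M$ of $m$ items. Bidder $i$ has a monotone \emph{valuation} $v^i:2^M\to\mathbb R_{\ge0}$ with $v^i(\emptyset)=0$. An \emph{allocation} is a tuple $(S^1,\dots,S^n)$ of disjoint bundles, and its \emph{welfare} is $\sum_i v^i(S^i)$. The maximum welfare is denoted $\OPT$.
\end{definition}

\lead{Notation:} For a vector $w\in\mathbb R^M$ we write $w(S)=\sum_{j\in S}w_j$. We let $\chi(S)=1$ if $S\neq\emptyset$ and $\chi(\emptyset)=0$. We write $x^+=\max\{x,0\}$ and $[K]=\{1,\dots,K\}$.

\begin{definition}{\bf (XOS valuation)}
A valuation $v$ is \emph{XOS} if for every bundle $S$ there is a vector $e\ge0$ with $e(S)=v(S)$ and $e(X)\le v(X)$ for all $X$.
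\end{definition}

Equivalently, $v$ is a maximum of non-negative additive functions. The class is closed under sums, maxima, and multiplication by non-negative constants.

\subsection{Randomized Mechanisms}

\begin{definition}{\bf (mechanism)}
A \emph{mechanism} maps each profile of declared valuations, taken from some domain, to a random allocation and to payments with finite expectations. A bidder's \emph{utility} is the value of its bundle minus its payment. The mechanism is an \emph{$\alpha$-approximation} if on every profile its expected welfare is at least $\alpha\cdot\OPT$.
\end{definition}

\begin{definition}{\bf (truthfulness)}
A mechanism is \emph{$\xi$-truthful} if, for all declarations of the others, a bidder with valuation $v$ cannot raise its expected utility by more than $\xi\cdot v(M)$ by declaring another valuation. It is \emph{truthful in expectation} if it is $0$-truthful.
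\end{definition}

\lead{Notation:} Fix a bidder and the declarations of the others. We denote by $U(v)$ the bidder's expected utility when its valuation is $v$ and it declares $v$. We write $\E_v$ for expectation over the bundle $S$ that it receives when it declares $v$.

\begin{lemma}\label{util}{\bf (utility comparison)}
In a $\xi$-truthful mechanism, any two valuations $v,v'$ of a bidder satisfy
\[
U(v')\ \ge\ U(v)+\E_v[v'(S)-v(S)]-\xi\, v'(M).
\]
\end{lemma}
\begin{proof}
A bidder with valuation $v'$ who declares $v$ has expected utility $U(v)+\E_v[v'(S)-v(S)]$.
\end{proof}

\subsection{Communication Considerations}

\begin{definition}{\bf (communication cost)}
A mechanism has \emph{communication cost} $C$ if its allocation can be sampled by a protocol of the following kind. Each bidder knows only its own declaration, messages and coins are public, and the allocation is determined by the messages and the coins. On every profile, the expected number of bits sent is at most $C$.
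\end{definition}

The protocol need not compute the payments, which only strengthens a lower bound. We use the following two results.

\begin{theorem}\label{disj}{\bf (Kalyanasundaram \& Schnitger, 1992; Razborov, 1992)}
Suppose that two players hold $K$-element sets $X,X'\subseteq[4K-1]$ with $|X\cap X'|\le1$. Any public-coin protocol that decides whether the sets intersect, with error at most $1/3$, sends $\Omega(K)$ bits in the worst case.
\end{theorem}

\begin{theorem}\label{hoef}{\bf (Hoeffding, 1963)}
Consider a sum of at most $N$ independent random variables, each confined to an interval of length $\ell$. The probability that it exceeds its mean by more than $t$ is at most $\exp(-2t^2/(N\ell^2))$. The same bound holds for falling below the mean.
\end{theorem}

\subsection{Example: Nearly Additive Valuations}

\begin{definition}{\bf ($\delta$-additive valuation)}
A valuation $v$ is \emph{$\delta$-additive} if there is a vector $w\ge0$ such that $|v(S)-w(S)|\le\delta\, w(M)$ for all $S$.
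\end{definition}

Two $\delta$-additive bidders pose no algorithmic difficulty. Each sends its vector, and every item goes to the bidder with the larger entry. Let $W^*$ be the sum of the larger entries. The resulting welfare is at least $(1-2\delta)W^*$ and $\OPT\le(1+2\delta)W^*$, so this is a $(1-4\delta)$-approximation.

Yet nearly additive XOS valuations can encode intricate preferences, as the next lemma shows.

\begin{lemma}\label{xos}
Let $h_1,\dots,h_s$ be monotone set functions that vanish on $\emptyset$, and suppose that adding an item raises $\sum_c h_c$ by at most $\lambda$. Let $x_1,\dots,x_s\ge0$ be vectors. Then
\[
v(S)=\sum_c\min\{h_c(S),x_c(S)\}+\lambda m\,\chi(S)
\]
is XOS.
\end{lemma}
\begin{proof}
Write $f_c=\min\{h_c,x_c\}$ and fix $S\ne\emptyset$. Put $e_c(X)=f_c(S)\,x_c(X\cap S)/x_c(S)$, with $e_c=0$ if $x_c(S)=0$. Define the additive function
\[
e(X)=\sum_c e_c(X)+\lambda m\,|X\cap S|/|S| .
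\]
Then $e(S)=v(S)$. Let $\emptyset\ne X\subseteq S$. We have $e_c(X)\le x_c(X)$ and $e_c(X)\le h_c(S)$, so $e_c(X)\le f_c(X)+h_c(S)-h_c(X)$. Summing over $c$ gives $\sum_c e_c(X)\le\sum_c f_c(X)+\lambda|S\setminus X|$. Also $\lambda m|X|/|S|\le\lambda m-\lambda|S\setminus X|$. Hence $e(X)\le v(X)$. For general $X$, we have $e(X)=e(X\cap S)\le v(X\cap S)\le v(X)$.
\end{proof}

\section{Limitations of Truthful-in-Expectation Mechanisms}

This section proves the lower bound. Section~\ref{dist} describes a distribution over two-bidder profiles. Sections~\ref{bob} and~\ref{alice} derive one constraint from the incentives of each bidder, and Section~\ref{welfare} combines them.

\begin{theorem}\label{main}
For every $\delta>0$ there are $\xi,\beta>0$ such that the following holds for all $n\ge2$ and all sufficiently large $m$. Consider a mechanism whose domain contains all $\delta$-additive XOS valuations with values in $\{0,1,\dots,m^2\}$. If it is $\xi$-truthful and a $(1/2+\delta)$-approximation, then its communication cost is at least $2^{\beta m}$.
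\end{theorem}

It suffices to treat two bidders, Alice and Bob, since the others may be given the zero valuation.

We first describe the idea. Bob's values for the items are spread over many scales. Alice values a small random set $H$ much more than Bob does, and the other items much less. Each bidder contributes about $V$ to the optimum. To obtain much more than $V$, a mechanism must serve Bob at a lower rate on $H$ than elsewhere.

The items are divided into blocks. In each block, Bob has $K$ candidates for Alice's set, of which the true one is not marked. He suffers a small penalty unless he is served at his average rate on all candidates but one in each block. The excepted candidates jointly select a sparse random \emph{target}, and he must also be served at his average rate on the part of the target that lies inside them. A cheap lie would let Bob avoid the penalty, so a truthful mechanism must avoid it for him.

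Thus a mechanism that protects $H$ has to except the true candidates and cut the selected target out of Alice's bundle. By changing her report in a single block, at negligible cost, Alice could cause an unrelated target to be cut out instead. We show that no mechanism with low communication can be truthful in the face of this option.

\subsection{The Hard Distribution}\label{dist}

Fix an integer $Q\ge\max\{100,26/\delta\}$ and define the following constants, in this order:
\begin{gather*}
\eps=1/Q,\qquad \Lambda=Q^{Q+2},\qquad \eta=\eps/\Lambda,\qquad \mu=\eps^2\eta,\qquad \gamma=(\eps\mu/\Lambda)^2,\\
J=2/\gamma,\qquad \theta=\eps\mu/(J\Lambda),\qquad R=J/\eps,\qquad s=\Lambda/(\theta\eps^2),\qquad \xi=\theta\eps^2/(2\Lambda).
\end{gather*}
The numbers $J$, $R$ and $s$ are integers. By making fewer than $s$ items worthless, we may assume that $m=sb$ for an integer $b$. Split $M$ into \emph{blocks} $M_1,\dots,M_s$ of size $b$, and let
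\[
K=\lfloor 2^{\gamma b/s}\rfloor=2^{\Omega(m)} .
\]
Throughout, $b$ is sufficiently large in terms of $Q$. A \emph{$p$-random subset} of a set contains each element independently with probability $p$. A \emph{list} is a collection of $K^{s-1}$ subsets of $M$, and a \emph{random list} consists of independent $\mu$-random subsets.

The following objects are drawn independently.
\begin{description}
\item[Levels] Each item $j$ has a level $z_j\in[Q]$, where $\Pr[z_j=z]=\kappa Q^{-z}$ and $\kappa$ is the normalizing constant.
\item[Candidates] For each $c\in[s]$ and $k\in[K]$, the set $Y_{c,k}$ is an $\eps$-random subset of $M_c$.
\item[Targets] For each $a\in[K]^s$, the set $T_a$ is a $\mu$-random subset of $M$.
\item[Guesses] A number $r$ is uniform in $\{0,\dots,R-1\}$, and $\cG$ is a collection of $rK$ independent random lists.
\end{description}
Let $H=\bigcup_c Y_{c,1}$. The \emph{weights} of Bob and Alice are, respectively,
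\[
w_j=Q^{z_j},\qquad\qquad
u_j=\begin{cases}Qw_j&\text{if } j\in H,\\ \eps w_j&\text{otherwise.}\end{cases}
\]
All weights lie in $[1,\Lambda]$. Put $W=\E[w(M_c)]$ and $V=sW$, so that $b\le W$ and $m\le V\le\Lambda m$. Each level contributes exactly $\eps W$ to $\E[w(M_c)]$.

\lead{Bob's valuation.} For $a\in[K]^s$ and $c\in[s]$, define
\[
\phi_{a,c}(S)=\min\Big\{w(S\cap M_c),\ \ \frac Q\mu\, w(S\cap Y_{c,a_c}\cap T_a),\ \ \min_{k\ne a_c}Q\,w(S\cap Y_{c,k})\Big\}.
\]
Let $\pen_{a,c}(S)=w(S\cap M_c)-\phi_{a,c}(S)\ge0$ and $\pen(S)=\min_a\sum_c\pen_{a,c}(S)$. Bob's valuation is
\[
v^B(S)=w(S)-\eta\,\pen(S)+\eps m\,\chi(S).
\]

\lead{Alice's valuation.} For a bundle $S$ and a set $T$, define
\[
d_c(S,T)=\big(u(S\cap M_c)-u(S\cap T\cap M_c)/\mu\big)^+,\qquad D(S,T)=\sum_c d_c(S,T).
\]
Thus $D$ measures how strongly $S$ avoids $T$. The \emph{score} of a list $\cL$ on $S$ is
\[
g(S,\cL)=\max_{T\in\cL}\ \min\big\{(D(S,T)-\eps V)^+,\ \eps V\big\}.
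\]
Let $\Gamma(S)$ be the sum of the $J$ largest scores on $S$ among the lists in $\cG$, or the sum of all the scores if there are fewer lists. Define
\[
v[u,\cG](S)=u(S)+\theta\,\Gamma(S)+2\eps m\,\chi(S).
\]
Alice's valuation is $v^A=v[u,\cG]$. We will use the same formula with other weights and other collections of lists.

\begin{lemma}\label{valid}
For every outcome of the draws, $v^B$ is XOS and $0\le v^B(S)-w(S)\le\eps m$ for all $S$. For every $u\in[1,\Lambda]^M$ and every collection $\cG$, the valuation $v[u,\cG]$ is XOS and $0\le v[u,\cG](S)-u(S)\le3\eps m$ for all $S$.
\end{lemma}
\begin{proof}
Since $\eta\Lambda=\eps$, we can write
\[
v^B=(1-\eta)w+\eta\max_a\Big(\sum_c\phi_{a,c}+\Lambda m\,\chi\Big).
\]
Apply Lemma~\ref{xos} with $\lambda=\Lambda$, taking $x_c$ to be the middle term of $\phi_{a,c}$ and $h_c$ to be the minimum of the other terms. This shows that $v^B$ is XOS. The bounds follow from $0\le\eta\,\pen(S)\le\eta\Lambda m=\eps m$ and $\pen(\emptyset)=0$.

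Adding an item changes each score by at most $\Lambda/\mu$, so it changes $\theta\Gamma$ by at most $\theta J\Lambda/\mu=\eps$. Hence $h(S)=\eps|S|+\theta\Gamma(S)$ is monotone, vanishes on $\emptyset$, and has marginals at most $2\eps$. By Lemma~\ref{xos} with a single term and $x(S)=2\eps|S|$, the function $h+2\eps m\chi$ is XOS. Adding the non-negative additive function $u(S)-\eps|S|$ gives $v[u,\cG]$. Finally, $0\le\theta\Gamma\le\theta J\eps V\le\eps m$.
\end{proof}

All weights are at least $1$, so these valuations are $\delta$-additive. The same is true of the one further valuation that appears in Lemma~\ref{boblemma}. Every valuation that we use takes rational values of size at most $2\Lambda m$, with a common denominator that depends only on $Q$. After multiplication by this denominator, all of them lie in the domain of the mechanism. We leave the scaling implicit.

\lead{Notation:} Fix a $\xi$-truthful mechanism. Let $(S^A,S^B)$ be its allocation on the profile $(v^A,v^B)$. An expectation without a subscript is over both the draws and the coins of the mechanism. Put $\tau=\theta\eps^2V$. The choice of constants gives
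\begin{equation}\label{small}
\Lambda b\le\tau\qquad\text{and}\qquad \xi\, v(M)\le\tau\ \text{ for every valuation $v$ that we use.}
\end{equation}

\subsection{The Mechanism Must Spare Bob the Penalty}\label{bob}

The first constraint does not depend on communication.

\begin{lemma}\label{boblemma}
$\E[\pen(S^B)]\le7\eps V$.
\end{lemma}
\begin{proof}
Let $a^*=(1,\dots,1)$ and $P=H\cap T_{a^*}$. Define $w'_j=Q^2w_j$ for $j\in P$ and $w'_j=w_j$ otherwise. Consider the lie
\[
v'(S)=w'(S)+\eps m\,\chi(S).
\]
Let $S'$ be Bob's bundle on the profile $(v^A,v')$. It is determined by $u$, $w'$, $\cG$ and the coins.

\begin{claim}\label{lie}
$\E[\pen(S')]\le5\eps V$.
\end{claim}
\begin{proof}
Fix a block $c$. We bound $\pen_{a^*,c}(S')$ by treating the terms of $\phi_{a^*,c}$ in turn.

For $k\ne1$, the candidate $Y_{c,k}$ is independent of the pair $(w,S')$. By Theorem~\ref{hoef}, except with probability $e^{-2\gamma b}$,
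\begin{equation}\label{other}
Q\,w(S'\cap Y_{c,k})\ \ge\ w(S'\cap M_c)-\eps b .
\end{equation}

For the middle term, condition on $u$, $w'$, $\cG$ and the coins. This fixes $S'$. The events $j\in P$ remain independent across items, since $(u_j,w'_j)$ depends only on the draws for item $j$. Let $F$ be the set of items $j\in M_c$ with $(u_j,w'_j)=(Q^{z+1},Q^{z+2})$ for some $1\le z\le Q-2$. Such a pair arises in exactly two ways:
\begin{itemize}
\item $j\in P$ and $z_j=z$, which has prior probability $\kappa Q^{-z}\eps\mu=\kappa Q^{-z-2}\cdot Q\mu$;
\item $j\notin H$ and $z_j=z+2$, which has prior probability $\kappa Q^{-z-2}(1-\eps)$.
\end{itemize}
So an item of $F$ lies in $P$ with conditional probability $Q\mu/(Q\mu+1-\eps)$. This is at least $Q\mu$, because $Q\mu\le\eps$. An item $j\in S'\cap F$ therefore contributes at least $(Q/\mu)\,Q^z\cdot Q\mu=w'_j$ to the conditional mean of $(Q/\mu)\,w(S'\cap P\cap M_c)$.

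Let $Z_c$ be the set of items of $M_c$ that lie in $H$ or have level $1$ or $2$. Then $F\supseteq M_c\setminus Z_c$, and $w'\ge w$. By Theorem~\ref{hoef}, except with probability $e^{-2\gamma b}$,
\begin{equation}\label{true}
\frac Q\mu\,w(S'\cap P\cap M_c)\ \ge\ w'(S'\cap F)-\eps b\ \ge\ w(S'\cap M_c)-w(Z_c)-\eps b .
\end{equation}

Note that $P\cap M_c=Y_{c,1}\cap T_{a^*}$. When (\ref{true}) and all $K-1$ instances of (\ref{other}) hold, we get $\pen_{a^*,c}(S')\le w(Z_c)+\eps b$. In any case $\pen_{a^*,c}(S')\le\Lambda b$. Since $\E[w(Z_c)]\le3\eps W$,
\[
\E[\pen_{a^*,c}(S')]\le3\eps W+\eps b+Ke^{-2\gamma b}\Lambda b\le5\eps W .
\]
Summing over the blocks proves the claim.
\end{proof}

Now fix all the draws. We have $v^B(S)-v'(S)=-\eta\,\pen(S)-(Q^2-1)\,w(S\cap P)$. Apply Lemma~\ref{util} to $v^B$ and $v'$ in both directions, and add the two inequalities. By (\ref{small}),
\[
\eta\,\E_{v^B}[\pen(S)]\ \le\ \eta\,\E_{v'}[\pen(S)]+Q^2w(P)+2\tau .
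\]
Average over the draws and divide by $\eta$. We have $Q^2\,\E[w(P)]/\eta=Q^2\eps\mu V/\eta=\eps V$. Also $2\tau/\eta\le\eps V$, because $\theta\le\eta$. Claim~\ref{lie} now gives the lemma.
\end{proof}

\subsection{Alice Cannot Be Kept Away from the Target}\label{alice}

For a block $c$, let $\cL_c=\{T_a: a_c=1\}$. This list contains the targets that can be selected when the true candidate is excepted in block $c$.

\begin{lemma}\label{alicelemma}
There is a constant $\beta'>0$, depending only on $Q$, such that the following holds. If the communication cost of the mechanism is at most $\beta'K$, then $\E[g(S^A,\cL_c)]\le13\eps^2V$ for every block $c$.
\end{lemma}
\begin{proof}
Fix $c$. Let $u^\circ$ agree with $u$ outside $M_c$, and let $u^\circ_j=\eps w_j$ for $j\in M_c$. The vector $u^\circ$ does not depend on the candidates of block $c$. Let $g^\circ$ denote scores computed with $u^\circ$. Passing from $u$ to $u^\circ$ affects only the term $d_c$, which lies in $[0,\Lambda b]$. By (\ref{small}) and $\theta J\le1$, for all bundles and lists,
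\begin{equation}\label{close}
|g-g^\circ|\le\tau\qquad\text{and}\qquad \big|v[u,\cG]-v[u^\circ,\cG]\big|\le2\tau .
\end{equation}

Draw $K$ further independent random lists $\cH_1,\dots,\cH_K$. Consider three alternative valuations of Alice:
\begin{align*}
v^\circ&=v[u^\circ,\ \cG],\\
v^+&=v[u^\circ,\ \cG\cup\{\cH_1,\cH_2,\dots,\cH_K\}],\\
v^\times&=v[u^\circ,\ \cG\cup\{\cL_c,\cH_2,\dots,\cH_K\}].
\end{align*}
Unions of collections keep multiplicities. The valuation $v^\times$ describes an Alice who has made one lucky guess. Bob's declaration is $v^B$ throughout.

Let $\mathcal N$ be the event that, for every bundle $S$, fewer than $J$ of the lists of $v^\times$ have a positive score $g^\circ$ on $S$.

\begin{claim}\label{few}
$\Pr[\mathcal N]\ge1-\eps$.
\end{claim}
\begin{proof}
Fix $r$, $u^\circ$ and $S$. The quantity $D(S,T)$ is the maximum, over all $2^s$ sets of blocks, of the sum of $u^\circ_j(1-\mathbf 1[j\in T]/\mu)$ over the items of $S$ in those blocks. For a $\mu$-random $T$, each such sum has mean zero. By Theorem~\ref{hoef} and $V\ge m$, we get $\Pr[D(S,T)>\eps V]\le2^se^{-2\gamma m}$.

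The valuation $v^\times$ has at most $RK$ lists. They are independent of each other and of $u^\circ$, and each contains $K^{s-1}$ sets. A union bound over the bundles and over the $J$-tuples of lists shows that $\mathcal N$ fails with probability at most
\[
2^m\big(RK^s\,2^se^{-2\gamma m}\big)^J\ \le\ 2^me^{-\gamma mJ}\ =\ (2/e^2)^m\ \le\ \eps. \qedhere
\]
\end{proof}

The next claim says that additional random guesses are almost worthless.

\begin{claim}\label{sat}
$\E[U(v^+)-U(v^\circ)]\le2\tau$.
\end{claim}
\begin{proof}
Let $f(t)$ be the expectation of $U(v[u^\circ,\cG_t])$, where $\cG_t$ consists of $tK$ fresh random lists. Since $r$ is uniform, the left-hand side equals
\[
\frac1R\sum_{t=0}^{R-1}\big(f(t+1)-f(t)\big)=\frac{f(R)-f(0)}R .
\]
The lists add at most $\theta J\eps V$ to the value of any bundle. So Lemma~\ref{util} gives $f(R)-f(0)\le\theta J\eps V+\tau=(R+1)\tau$.
\end{proof}

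The following claim says that the mechanism cannot find the lucky guess. It is the only place where communication is used.

\begin{claim}\label{search}
Let $S^\times$ be Alice's bundle on the profile $(v^\times,v^B)$. If $\beta'$ is small enough, then $\Pr[g^\circ(S^\times,\cL_c)>0]\le2\eps$.
\end{claim}
\begin{proof}
Suppose that the probability exceeds $2\eps$. We construct a protocol for the problem of Theorem~\ref{disj}, in which Alice holds $X$ and Bob holds $X'$.

Using public coins, the players draw the levels, the candidates of all blocks other than $c$, and the collection $\cG$. For every $x\in[4K-1]$ they also draw an $\eps$-random set $Y^x\subseteq M_c$ and a random list $\cL^x$. The sets of $\cL^x$ are indexed by the $K^{s-1}$ choices of one candidate in each of the other blocks.

Alice forms the valuation $v[u^\circ,\cG\cup\{\cL^x:x\in X\}]$. Bob uses the sets $Y^x$ with $x\in X'$ as his $K$ candidates for block $c$. He takes from $\cL^x$ the targets that correspond to the choice of $Y^x$, and forms his valuation as in Section~\ref{dist}. Both valuations are in the domain, by Lemma~\ref{valid}. The players run the mechanism. Alice then sends the first $J$ elements $x\in X$ for which $\cL^x$ has a positive score $g^\circ$ on her bundle, or all such elements if there are fewer. Bob announces an intersection if one of them belongs to $X'$.

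If $X$ and $X'$ are disjoint, no intersection is announced. Suppose that $X\cap X'=\{x^*\}$. Bob's valuation does not depend on how the candidates of block $c$ are numbered, so we may give $Y^{x^*}$ the number $1$. Then $\cL^{x^*}=\cL_c$, and the other $K-1$ lists $\cL^x$ of Alice are independent of everything that Bob uses. The two valuations and the list $\cL^{x^*}$ are thus distributed exactly as $v^\times$, $v^B$ and $\cL_c$. By our supposition and Claim~\ref{few}, Alice sends $x^*$ with probability more than $\eps$.

Repeat this $3Q$ times with fresh coins, and abort if the communication exceeds ten times the bound on its expectation. The error is at most $e^{-3}+1/10<1/3$. The number of bits sent is $O(Q(\beta'K+J\log K))$. For small $\beta'$ and large $K$, this contradicts Theorem~\ref{disj}.
\end{proof}

We now compare Alice's utilities. Fix all the draws. We always have $v^\times\ge v^\circ$. On the event $\mathcal N$ every positive score is counted, so $v^\times(S)\ge v^\circ(S)+\theta g^\circ(S,\cL_c)$ for all $S$. We also always have $v^+(S)\ge v^\times(S)-\theta g^\circ(S,\cL_c)$. Together with (\ref{small}) and (\ref{close}), three applications of Lemma~\ref{util} give
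\begin{align*}
U(v^A)&\ge U(v^\circ)-3\tau,\\
U(v^\times)&\ge U(v^A)+\theta\,\mathbf 1_{\mathcal N}\,\E_{v^A}[g^\circ(S,\cL_c)]-3\tau,\\
U(v^+)&\ge U(v^\times)-\theta\,\E_{v^\times}[g^\circ(S,\cL_c)]-\tau .
\end{align*}
Add these inequalities and average over the draws. Scores are at most $\eps V$, so
\[
\theta\,\E[g^\circ(S^A,\cL_c)]\ \le\ \E[U(v^+)-U(v^\circ)]+\theta\eps V\Big(\Pr[g^\circ(S^\times,\cL_c)>0]+1-\Pr[\mathcal N]\Big)+7\tau .
\]
By Claims~\ref{few}, \ref{sat} and~\ref{search}, the right-hand side is at most $2\tau+3\tau+7\tau=12\theta\eps^2V$. Dividing by $\theta$ and applying (\ref{close}) once more completes the proof of Lemma~\ref{alicelemma}.
\end{proof}

\subsection{Bounding the Welfare}\label{welfare}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the communication cost is at most $\beta'K$. We show that the mechanism is not a $(1/2+\delta)$-approximation. Since $K=2^{\Omega(m)}$, this proves the theorem.

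Let $\mathcal E$ be the event that, for all $c$ and $a$,
\[
u(M_c)\le(1+3\eps)W\qquad\text{and}\qquad u(T_a\cap M_c)/\mu\le(1+3\eps)W .
\]
We have $\E[u(M_c)]\le(1+\eps)W$. Apply Theorem~\ref{hoef} with deviation $\eps b$, first to $u(M_c)$ and then, given $u$, to $u(T_a\cap M_c)/\mu$. It follows that $\mathcal E$ fails with probability at most $s(1+K^s)e^{-2\gamma b}$, which tends to zero. The welfare never exceeds $4\Lambda m$, so the failure of $\mathcal E$ contributes at most $\eps V$ to its expectation.

Assume that $\mathcal E$ holds. Let $a$ attain the minimum in the definition of $\pen(S^B)$.

\begin{claim}\label{block}
For every block $c$,
\[
u(S^A\cap M_c)+w(S^B\cap M_c)\ \le\ (1+3\eps)W+\pen_{a,c}(S^B)+\mathbf 1[a_c=1]\,d_c(S^A,T_a).
\]
\end{claim}
\begin{proof}
Recall that $w(S^B\cap M_c)=\phi_{a,c}(S^B)+\pen_{a,c}(S^B)$, that $u=Qw$ on $Y_{c,1}$, and that $S^A$ and $S^B$ are disjoint. If $a_c\ne1$, then
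\[
\phi_{a,c}(S^B)\le u(S^B\cap Y_{c,1})\le u(M_c)-u(S^A\cap M_c).
\]
If $a_c=1$, then
\begin{align*}
\phi_{a,c}(S^B)&\le u(S^B\cap Y_{c,1}\cap T_a)/\mu\\
&\le u(T_a\cap M_c)/\mu-u(S^A\cap T_a\cap M_c)/\mu\\
&\le u(T_a\cap M_c)/\mu-u(S^A\cap M_c)+d_c(S^A,T_a).
\end{align*}
In both cases the claim follows from $\mathcal E$.
\end{proof}

\begin{claim}\label{deficit}
$\displaystyle\sum_{c:\,a_c=1}d_c(S^A,T_a)\ \le\ 2\eps V+\frac2{\eps s}\sum_{c=1}^s g(S^A,\cL_c)$.
\end{claim}
\begin{proof}
This is clear if $D(S^A,T_a)\le2\eps V$. Otherwise, consider a block with $a_c=1$. Then $T_a\in\cL_c$, so $g(S^A,\cL_c)=\eps V$. Hence $d_c(S^A,T_a)\le u(M_c)\le2W=\frac2{\eps s}\,g(S^A,\cL_c)$.
\end{proof}

Sum Claim~\ref{block} over the blocks and apply Claim~\ref{deficit}. By Lemma~\ref{valid}, the welfare exceeds $u(S^A)+w(S^B)$ by at most $4\eps V$. By Lemmas~\ref{boblemma} and~\ref{alicelemma}, and allowing for the failure of $\mathcal E$, the expected welfare is at most
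\[
(1+3\eps)V+7\eps V+(2\eps V+26\eps V)+4\eps V+\eps V=(1+43\eps)V .
\]
On the other hand, giving $H$ to Alice and the remaining items to Bob shows that
\[
\E[\OPT]\ge\E[u(H)+w(M\setminus H)]=(2-\eps)V .
\]
The approximation ratio is therefore at most $(1+43\eps)/(2-\eps)\le1/2+25\eps<1/2+\delta$.
\end{proof}

\begin{corollary}\label{sep}
Fix $\delta>0$ and $n\ge2$. No truthful-in-expectation mechanism for $n$ XOS bidders gives a $(1/2+\delta)$-approximation with polynomial communication, or with polynomially many value and demand queries.
\end{corollary}

The statement about queries follows because, on our domain, each answer takes $O(m)$ bits. Without incentives, such queries achieve $1-(1-1/n)^n>0.63$ (Feige, 2009).

\lead{Remarks} The theorem does not require individual rationality or non-negative payments. It also covers deterministic and universally truthful mechanisms, with the approximation measured in expectation. It cannot be extended to submodular valuations, since Qiu (2026) gives a universally truthful $0.618$-approximation for two submodular bidders. The constants $\xi$ and $\beta$ are very small functions of $\delta$, and we have not tried to optimize them.

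\lead{Open Questions} We do not know whether a bound below $1/2$ holds for four or more bidders. Our proof treats the two bidders differently. Bob's valuation lists candidates for Alice's set, while nothing in Alice's valuation allows the mechanism to recognize Bob's lie. If every bidder listed candidates for the others, such lies could be recognized. A bound below $1/2$ would also separate mechanisms from algorithms for subadditive bidders, where algorithms achieve $1/2$ (Feige, 2009).

\section{Group Lottery Mechanisms}

This section gives a mechanism for $n$ XOS bidders whose guarantee does not depend on $m$. The obstacle exposed in the previous section is a cycle: Alice's report affects Bob's bundle, and Bob's bundle then affects what is left for Alice. We avoid such cycles by dividing the bidders into groups and serving one member of each group. The other members compete with the winner only through the price. Their competition keeps the winner from taking any particular item too often.

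\subsection{The Mechanism}

\begin{definition}{\bf (fractional allocation)}
A \emph{fractional allocation} of a set $A$ of items to a group $G$ of bidders is a non-negative vector $x=(x^i_S)_{i\in G,\,S\subseteq A}$ such that
\[
\sum_S x^i_S=1\ \text{ for all } i\in G,\qquad\qquad \sum_{i\in G}\ \sum_{S\ni j}x^i_S\le1\ \text{ for all } j\in A .
\]
We write $v^i(x)=\sum_S x^i_S\,v^i(S)$, and denote the maximum of $\sum_{i\in G}v^i(x)$ by $\LP(G,A)$.
\end{definition}

Assume that values are integers of polynomial length. An optimal fractional allocation with polynomial support can then be found exactly with polynomially many demand and value queries, and hence with polynomial communication (Nisan \& Segal, 2006; Blumrosen \& Nisan, 2009).

Let $n\le k(k+1)/2$. By adding dummy bidders with zero valuations, we may assume that equality holds. The mechanism appears in Figure~\ref{fig}.

\begin{figure}[h]
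\centering
\fbox{\parbox{0.94\textwidth}{
Fix in advance a partition of the bidders into groups $G_k,\dots,G_1$ with $|G_t|=t$. Set $A_k=M$. For $t=k,k-1,\dots,1$, do the following.
\begin{description}
\item[Optimization] Compute an optimal fractional allocation $x$ of $A_t$ to $G_t$, according to the declared valuations.
\item[Allocation] Choose $i\in G_t$ uniformly at random. Draw a bundle $S$ with probability $x^i_S$, give it to $i$, and set $A_{t-1}=A_t\setminus S$. The other members of $G_t$ receive nothing and pay nothing.
\item[Payment] Charge bidder $i$ the amount $p^i=\LP(G_t\setminus\{i\},A_t)-\sum_{l\in G_t\setminus\{i\}}v^l(x)$, according to the declared valuations.
\end{description}
}}
\caption{The Group Lottery Mechanism}\label{fig}
\end{figure}

The mechanism solves at most $2k$ linear programs, so its communication cost is polynomial.

\subsubsection{A small example}

Take three bidders and $k=2$. The first two bidders divide all the items fractionally, and a coin flip determines which of them receives its share. The third bidder gets what is left for free. The first two bidders thus obtain half of their joint fractional optimum. Every item is left over with probability at least $1/2$, so the third bidder obtains half of its value for any fixed bundle.

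\subsection{Truthfulness and Welfare}

\begin{theorem}\label{mech}
The group lottery mechanism is truthful in expectation. For $n\le k(k+1)/2$ XOS bidders, it is a $1/k$-approximation.
\end{theorem}
\begin{proof}
Consider a bidder $i\in G_t$. Its declaration affects neither $A_t$ nor the choice of the winner in its group. Condition on $A_t$ and on $i$ being chosen. Its expected utility is then
\[
v^i(x)+\sum_{l\in G_t\setminus\{i\}}v^l(x)-\LP(G_t\setminus\{i\},A_t),
\]
where $v^i$ is its actual valuation and the other valuations are as declared. Neither the last term nor the set of fractional allocations depends on its declaration. A truthful declaration makes $x$ maximize the sum of the first two terms. So the mechanism is truthful in expectation.

\begin{claim}\label{avail}
For every item $j$ and every $t\in[k]$, $\Pr[j\in A_t]\ge t/k$.
\end{claim}
\begin{proof}
This holds for $t=k$. Given $A_t$, an item $j\in A_t$ is allocated in round $t$ with probability $\frac1t\sum_{i\in G_t}\sum_{S\ni j}x^i_S\le1/t$. By downward induction, $\Pr[j\in A_{t-1}]\ge\frac tk\,(1-\frac1t)=\frac{t-1}k$.
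\end{proof}

Let $(O^1,\dots,O^n)$ be an optimal allocation. For each $i$, choose a vector $e^i\ge0$ with $e^i(O^i)=v^i(O^i)$ and $e^i(X)\le v^i(X)$ for all $X$. Giving $O^i\cap A_t$ to each $i\in G_t$ is a feasible fractional allocation. By Claim~\ref{avail}, the expected welfare of round $t$ is
\[
\frac1t\,\E[\LP(G_t,A_t)]\ \ge\ \frac1t\sum_{i\in G_t}\E[e^i(O^i\cap A_t)]\ \ge\ \frac1k\sum_{i\in G_t}v^i(O^i).
\]
Summing over the rounds gives $\OPT/k$.
\end{proof}

Together with Theorem~\ref{main}, this settles two cases.

\begin{corollary}
For two XOS bidders, and also for three, the best constant ratio achievable by a truthful-in-expectation mechanism with polynomial communication is exactly $1/2$.
\end{corollary}

\subsection{Individual Rationality}

As described, the mechanism may charge a winner more than the value of the bundle that happens to be drawn. A device of Lavi and Swamy (2011) removes this defect.

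\begin{proposition}
Suppose that the winner is charged $p^i\cdot v^i(S)/v^i(x)$, computed from the declared valuations, and is charged nothing if $v^i(x)=0$. Then Theorem~\ref{mech} still holds, payments are non-negative, and a truthful bidder never has negative utility.
\end{proposition}
\begin{proof}
The restriction of $x$ to $G_t\setminus\{i\}$ is feasible, so $p^i\ge0$. Also $\LP(G_t\setminus\{i\},A_t)\le\LP(G_t,A_t)$, so $p^i\le v^i(x)$. The new charge therefore lies in $[0,v^i(S)]$. Its expectation equals $p^i$ under every declaration, so the incentives are unchanged.
\end{proof}

\section{Conclusion and Future Research}

For XOS bidders, relaxing truthfulness to hold only in expectation does not close the gap between mechanisms and algorithms. With two bidders, no mechanism of subexponential communication improves on a coin flip by a constant, even when the valuations are nearly additive. With more bidders, lotteries do help. They reach the optimal ratio $1/2$ for three bidders and a ratio of order $1/\sqrt n$ in general.

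The main remaining question is whether the loss must grow with the number of bidders. Combined with the mechanism of Rubinstein and Singla (2026), our results place the optimal loss factor between $2$ and $O(\min\{\sqrt n,\log\log m\})$. Our mechanism spends a fresh group of bidders on every winner. It would be interesting to know whether this is necessary. The corresponding questions for submodular and subadditive bidders are open as well.

\section*{References}
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{1pt}}
\item Assadi, S., Khandeparkar, H., Saxena, R.~R., \& Weinberg, S.~M. (2020). Separating the communication complexity of truthful and non-truthful combinatorial auctions. In \emph{Proc.\ STOC}.
\item Bikhchandani, S., Chatterji, S., Lavi, R., Mu'alem, A., Nisan, N., \& Sen, A. (2006). Weak monotonicity characterizes deterministic dominant-strategy implementation. \emph{Econometrica}, 74(4).
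\item Blumrosen, L., \& Nisan, N. (2009). On the computational power of demand queries. \emph{SIAM Journal on Computing}, 39(4).
\item Clarke, E.~H. (1971). Multipart pricing of public goods. \emph{Public Choice}, 11.
\item Dobzinski, S. (2011). An impossibility result for truthful combinatorial auctions with submodular valuations. In \emph{Proc.\ STOC}.
\item Dobzinski, S. (2016). Computational efficiency requires simple taxation. In \emph{Proc.\ FOCS}.
\item Dobzinski, S., Fu, H., \& Kleinberg, R. (2010). Truthfulness via proxies. arXiv:1011.3232.
\item Dobzinski, S., Nisan, N., \& Schapira, M. (2010). Approximation algorithms for combinatorial auctions with complement-free bidders. \emph{Mathematics of Operations Research}, 35(1).
\item Dobzinski, S., \& Schapira, M. (2006). An improved approximation algorithm for combinatorial auctions with submodular bidders. In \emph{Proc.\ SODA}.
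\item Dobzinski, S., \& Vondr\'ak, J. (2012). The computational complexity of truthfulness in combinatorial auctions. In \emph{Proc.\ EC}.
\item Dughmi, S., \& Vondr\'ak, J. (2011). Limitations of randomized mechanisms for combinatorial auctions. In \emph{Proc.\ FOCS}.
\item Feige, U. (2009). On maximizing welfare when utility functions are subadditive. \emph{SIAM Journal on Computing}, 39(1).
\item Groves, T. (1973). Incentives in teams. \emph{Econometrica}, 41(4).
\item Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. \emph{Journal of the American Statistical Association}, 58(301).
\item Kalyanasundaram, B., \& Schnitger, G. (1992). The probabilistic communication complexity of set intersection. \emph{SIAM Journal on Discrete Mathematics}, 5(4).
\item Kesselheim, T., Radke, K., T\"onnis, A., \& V\"ocking, B. (2013). An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. In \emph{Proc.\ ESA}.
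\item Lavi, R., \& Swamy, C. (2011). Truthful and near-optimal mechanism design via linear programming. \emph{Journal of the ACM}, 58(6).
\item Nisan, N., \& Ronen, A. (2007). Computationally feasible VCG mechanisms. \emph{Journal of Artificial Intelligence Research}, 29, 19--47.
\item Nisan, N., \& Segal, I. (2006). The communication requirements of efficient allocations and supporting prices. \emph{Journal of Economic Theory}, 129(1).
\item Qiu, F.~V. (2026). The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773.
\item Qiu, F.~V., \& Weinberg, S.~M. (2024). Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. In \emph{Proc.\ STOC}.
\item Razborov, A.~A. (1992). On the distributional complexity of disjointness. \emph{Theoretical Computer Science}, 106(2).
\item Reiffenh\"auser, R. (2019). An optimal truthful mechanism for the online weighted bipartite matching problem. In \emph{Proc.\ SODA}.
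\item Ron, S., Thomas, C., Weinberg, S.~M., \& Zhang, Q. (2024). Communication separations for truthful auctions: Breaking the two-player barrier. arXiv:2409.08241.
\item Rubinstein, A., \& Singla, S. (2026). Improved combinatorial auctions with and without samples. arXiv:2610.17517.
\item Vickrey, W. (1961). Counterspeculation, auctions, and competitive sealed tenders. \emph{Journal of Finance}, 16(1).
\end{list}

\end{document}
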